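\documentclass[onecolumn,amsmath,amssymb,prb]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title{Exponentially sharp phase diagram of weakly disordered Quantum spin-Hall wells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the lattice model of HgTe/CdTe wells in the space of Dirac mass, Fermi level and disorder strength $W$. For small $W$ and conserved $S_z$, we prove that the Quantum spin-Hall and the normal insulating phases contain two opposite cones of localized points, which come within $e^{-c/W^2}$ of a common renormalized Dirac point. The localization length is at most a constant over the renormalized mass. This follows from a general theorem on two dimensional lattice Dirac operators with site and bond disorder, which controls the disorder up to lengths $e^{c/W^2}$. Without $S_z$ conservation we locate the transition to within $O(W^{5/2})$. In both cases the topological Anderson insulator so obtained is connected to the clean Quantum spin-Hall phase. We also prove that this connection is not universal: random hopping can create a Quantum spin-Hall phase in a well that has none at zero disorder, for any mass and Fermi level.
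\end{abstract}

\maketitle

HgTe/CdTe quantum wells become Quantum spin-Hall (QSH) insulators when their bands are inverted.\cite{BHZ} Simulations showed that disorder can produce helical edge channels even when the band order is normal, a regime named the topological Anderson insulator (TAI).\cite{Li} The effect was traced to a shift of the Dirac mass $\Delta$ and of the Fermi level $E_F$ in the Born approximation.\cite{Groth} Prodan\cite{Prodan} then computed the spin-Chern number over the three dimensional space $(\Delta,E_F,W)$, on lattices of up to $50\times50$ sites, and found that the TAI belongs to the QSH phase (see also Ref.~\onlinecite{Yamakage}). He asked how general this conclusion is, in particular for disorder in the hopping terms.

The model of Ref.~\onlinecite{Prodan} is
\begin{equation}\label{H0}
H_0(k)=-D\lambda+(\Delta-B\lambda)\sigma_z+A(\sin k_1\,\sigma_xS_z+\sin k_2\,\sigma_y)+\Lambda(\sin k_2\,\sigma_zS_x-\sin k_1\,S_y),
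\end{equation}
where $\lambda=2(2-\cos k_1-\cos k_2)$, and $\sigma$ and $S$ are Pauli matrices for orbital and spin. Each orbital of each site receives an independent, spin independent potential, uniform in $[-W/2,W/2]$. For $D=\Lambda=0$ and $E_F$ in the gap, the clean spin-Chern number has $|C_s|=1$ if $0<\Delta/B<8$, $\Delta/B\ne4$. It vanishes if $\Delta-B\lambda$ has a fixed sign.

Mathematical results on the TAI are recent. Bal and Dang\cite{BalDang} derived the mass shift by homogenization for periodic fluctuations. The closest work to ours is that of Bal,\cite{Bal} who treats random continuum models, including a version of Eq.~(\ref{H0}). He proves that an interface index takes the value predicted by the Born approximation in the homogenization limit, and does not address localization. Panati, Rojas-Molina and Rossi\cite{PRR} prove that delocalization separates regions of different Chern number, with localization coming from spectral gaps, band edges or large disorder. On the numerical side, bond disorder was studied in Ref.~\onlinecite{Song}. A Chern phase disconnected from the clean one was found in an impurity model, by a $T$-matrix expansion and simulations, in Ref.~\onlinecite{Neehus}.

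The difficulty in going beyond the Born approximation is that disorder is marginal for two dimensional Dirac fermions.\cite{Ludwig} Every doubling of the length scale contributes a relative correction of order $W^2$, so weak coupling is expected to hold up to lengths $e^{c/W^2}$. In this work we control the model up to such lengths. We obtain localization and the value of the invariants for renormalized masses as small as $e^{-c/W^2}$, whereas the Born shift itself is of order $W^2$ (Theorems~\ref{main} and \ref{conserving}). We also treat $\Lambda\ne0$ (Theorem~\ref{rashba}), and we answer Prodan's question with an example in which the TAI is a distinct phase (Theorem~\ref{distinct}).

The proof integrates out momentum shells in the manner of Wilson and Polchinski.\cite{Polchinski} We bound the sensitivity of the effective potential to the disorder through an $\ell^4$ estimate on correctors, an idea from stochastic homogenization.\cite{GloriaOtto} That estimate is made uniform in the number of scales by a Carleson norm, as in other scale critical problems.\cite{KochTataru} Related results, obtained by diagrammatic expansions, are localization near a renormalized band edge\cite{Elgart} and the analysis of the marginal four dimensional Anderson Hamiltonian.\cite{GabrielRosati,DengShen}

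\section{The model systems}

Let $\cD$ be a self-adjoint, translation invariant operator of finite range on $\ell^2(\mathbb Z^2,\mathbb C^n)$ whose symbol satisfies
\begin{equation}\label{dirac}
\cD(0)=0,\qquad \|\cD(k)^{-1}\|\le C/|k|\quad\text{for }0\ne k\in[-\pi,\pi]^2 .
\end{equation}
We consider
\begin{equation}
H(M)=\cD+M+V_\omega,\qquad V_\omega=W\sum_{x,a}\omega_{x,a}v_{x,a}.
\end{equation}
Here $M$ is a Hermitian $n\times n$ matrix acting on every site. It includes the term $-E_F$, so the Fermi level is always at zero. The $\omega_{x,a}$ are independent and uniform in $[-\frac12,\frac12]$. The $v_{x,a}$ are the translates by $x$ of finitely many self-adjoint operators of finite support. We assume that these include a family of on-site projectors whose sum is the identity on one site, and we call the corresponding $\omega_{x,a}$ the on-site variables. We write $|\cdot|$ for the Euclidean norm of vectors and of matrices.

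A point of parameter space is called \emph{localized} if there are $\tau\in(0,\frac12)$, $C$ and $\xi$ such that the Aizenman--Molchanov bound
\begin{equation}\label{loc}
\sup_{\eta\ne0}\E\,|(H-i\eta)^{-1}(x,y)|^\tau\le Ce^{-|x-y|/\xi}
\end{equation}
holds throughout a neighborhood of that point. The parameters are $M$, $W$ and the clean hopping amplitudes. Localized points form an open set. By the Combes--Thomas estimate, a point is localized if there is a fixed spectral gap around zero for all $\omega$.

We call $M\ne0$ \emph{$\varepsilon$-gapped} if
\[
\|(k\cdot\nabla\cD(0)+M)^{-1}\|\le(\varepsilon\|M\|)^{-1}\quad\text{for all }k\in\mathbb R^2 .
\]
This condition is invariant under $M\to tM$, $t>0$. Since $\cD(k)^{-1}$ is integrable, $\cD^{-1}$ has a kernel, and we can define the Born operator
\begin{equation}
\cB=\tfrac1{12}\sum_{x,a}v_{x,a}\cD^{-1}v_{x,a}.
\end{equation}
It is translation invariant and of finite range, with symbol $\cB(k)$.

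\begin{theorem}\label{main}
For every $\varepsilon\in(0,1)$ there are $c,C,W_0>0$ with the following property. For $0<W\le W_0$ there is a Hermitian matrix
\begin{equation}\label{born}
M_c=W^2\cB(0)+O(W^{5/2})
\end{equation}
such that, whenever $M$ is $\varepsilon$-gapped and
\[
e^{-c/W^2}\le\|M\|\le c,
\]
the operator $H(M_c+M)$ is localized with $\xi\le C/\|M\|$. Its Chern number equals that of the clean operator $\cD+M$. The same holds for the $\mathbb Z_2$ index if $\cD$, $M$ and the $v_{x,a}$ have an odd time reversal symmetry.

The matrix $M_c$ is invariant under every on-site unitary or antiunitary map which, possibly combined with $x\to-x$, preserves $\cD$ and the law of $V_\omega$.
\end{theorem}

\section{The invariants and a localization criterion}

Let $P$ be the projector onto the negative spectrum of $H$. Let $u$ be multiplication by the phase of $x_1+ix_2-\frac{1+i}2$, and set $Z=P-uPu^*$. We use the following known facts. Under Eq.~(\ref{loc}), $Z$ is almost surely in the third Schatten class, and $\mathrm{Tr}\,Z^3$ is a nonrandom integer equal to the non-commutative Chern number.\cite{ASS,BES,AG} For $\Lambda=0$, the Chern number of the spin-up block is $C_s$. With odd time reversal symmetry, the $\mathbb Z_2$ index is $\dim\ker(Z-1)$ mod 2. It is nonrandom, and it is stable under small norm changes of $Z$ because the eigenvalues in $(0,1)$ have even multiplicity.\cite{KK} For $\Lambda=0$ it equals $C_s$ mod 2.

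The next two lemmas adapt known arguments\cite{RSB,ASFH} to our setting.

\begin{lemma}\label{constant}
Both invariants are constant on connected sets of localized points.
\end{lemma}

\begin{proof}
By Eq.~(\ref{loc}) with $x=y$, zero is almost surely not an eigenvalue. For $x\ne y$ we then have $P(x,y)=-\frac1{2\pi}\int(H-i\eta)^{-1}(x,y)\,d\eta$. The integrand is at most $C\min(|\eta|^{-1},\eta^{-2})$, and the power $1-\tau$ of this bound is integrable. Hence $\E|P(x,y)|\le Ce^{-|x-y|/\xi}$, locally uniformly in the parameters.

If the parameters converge to a localized point, the projectors $P'$ converge strongly to $P$ almost surely. Splitting $Z-Z'$ into diagonals gives
\[
\E\|Z-Z'\|_3\le C\sum_d|d|\,\big(\E|(P-P')(0,d)|^3\big)^{1/3},
\]
which tends to zero by dominated convergence. So the invariants are locally constant.
\end{proof}

\begin{lemma}\label{criterion}
There is $K_0$ such that the following holds for $0<\gamma,W\le\frac12$. Put $\zeta=\gamma W$, $\ell=\lceil K_0\gamma^{-1}\ln(1/\zeta)\rceil$ and $X=[-\ell,\ell]^2$. Suppose that, with probability at least $1-\zeta^{K_0}$,
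\begin{equation}\label{localgap}
\|H\psi\|\ge\gamma\|\psi\|\quad\text{for all $\psi$ supported in }X.
\end{equation}
Then $H$ is localized with $\xi\le C/\gamma$.
\end{lemma}

Equation~(\ref{localgap}) involves the full operator $H$, so edge states of a finite sample do not affect it.

\begin{proof}
For nearby parameters Eq.~(\ref{localgap}) holds with $\gamma/2$, which is all we use. Let $G_X$ be the resolvent at $i\eta$ of the restriction of $H$ to $X$, and similarly for other sets, with $G=G_{\mathbb Z^2}$. Let $r$ bound the range of the hopping and the diameters of the supports of the $v_{x,a}$. Let $\E_{xy}$ average over the on-site variables at $x$ and $y$, and take $\tau=1/(8n)$. We need two facts.

(a) In any domain, $\E_{xy}|G_X(x,y)|^t\le C_tW^{-t}$ for $t<1$. Indeed, a common shift of these variables by $s$ turns the block of $G_X$ on $\{x,y\}$ into $(Ws+K)^{-1}$, where $\mathrm{Im}\,K$ has a definite sign. For such $K$ the set $\{s:|(s+K)^{-1}|>b\}$ has measure at most $C/b$.\cite{AENSS}

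(b) Every entry $g$ of $G$ obeys $(\E_{xy}|g|^{2\tau})^{1/2}\le C\,\E_{xy}|g|^\tau$. Indeed, $g=p/p'$ with polynomials of degree at most $2n$ in these variables. By the Remez inequality\cite{BG} $\PP(|p|\le t\sup|p|)\le Ct^{1/2n}$, both sides are comparable to $(\sup|p|/\sup|p'|)^\tau$.

Let $z\in X$ lie within $r$ of $X^c$, and let $\psi$ be a column of $G_X(\cdot,z)$. Set $h(x)=(e^{-\kappa|x|_\infty}-e^{-\kappa\ell/2})_+$. Then $(H-i\eta)h\psi=[H,h]\psi$, so on the event (\ref{localgap})
\[
\tfrac\gamma2\|h\psi\|\le C\kappa\big(\|h\psi\|+e^{-\kappa\ell/2}\|\psi\|\big).
\]
Choosing $C\kappa=\gamma/4$ gives $|\psi(0)|\le2e^{-\kappa\ell/2}\|\psi\|$. Fact (a), with the Cauchy--Schwarz inequality on the complementary event, yields
\[
\E|G_X(0,z)|^\tau\le b:=CW^{-\tau}\big(\ell^2e^{-\tau\kappa\ell/2}+\zeta^{K_0/2}\big).
\]

Let $X'$ be the complement of $[-\ell-2r,\ell+2r]^2$, and let $y\in X'$. The resolvent identity gives
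\begin{align*}
G(0,y)&=\sum G_X(0,z_1)H(z_1,z_2)G(z_2,z_3)H(z_3,z_4)G_{X'}(z_4,y),\\
G_{X'}(z_4,y)&=G(z_4,y)+\sum G_{X'}(z_4,z_5)H(z_5,z_6)G(z_6,y),
\end{align*}
where the sums run over bonds crossing the boundaries of $X$ and $X'$. In the first line the two outer resolvents are independent of each other and of the on-site variables at $z_2,z_3$. We remove the middle one by (a). In the second line we use the Cauchy--Schwarz inequality for $\E_{z_4z_5}$, then (a) and (b). The result is
\[
\E|G(0,y)|^\tau\le C\ell^3W^{-2\tau}b\max_{|z|_\infty\le2\ell}\E|G(z,y)|^\tau .
\]
Since $\ell\le2K_0\zeta^{-2}$ and $e^{-\kappa\ell}\le\zeta^{cK_0}$, the prefactor is at most $\zeta$ when $K_0$ is large. Translation invariance, iteration and (a) give Eq.~(\ref{loc}) with $\xi\le C\ell/\ln(1/\zeta)\le C/\gamma$.
\end{proof}

\section{Renormalization analysis}

In this section we prove Theorem~\ref{main}. We work on the torus of side $L=4^N$, where $N\ge10$ and
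\[
\beta=W\sqrt N
\]
is small. Scale indices range from $0$ to $N$. Constants do not depend on the scale, on $N$ or on $W$.

\subsection{The effective potentials}

Fix a smooth radial function $\chi$ with $0\le\chi\le1$, equal to 1 for $|k|\le1$ and to 0 for $|k|\ge2$. Let $\chi_j$ be the Fourier multiplier $\chi(2^jk)$ for $j\ge1$, and $\chi_j=1$ for $j\le0$. Define
\[
\cC_j=(1-\chi_j)\cD^{-1},\qquad g_j=2^{-j}(\cC_{j+1}-\cC_j).
\]
Then $\chi_j\chi_{j+1}=\chi_{j+1}$, $\chi_{j-1}g_j=g_j$ and $\chi_{j+2}g_j=0$. With $w_j(x)=1+2^{-j}|x|$ and an exponent $q\ge7$ fixed below, set
\[
\|K\|_{(j)}=\max_{x,y}4^jw_j(x-y)^q|K(x,y)|.
\]
We will often use
\begin{equation}\label{conv}
\sum_zw_j(x-z)^{-p}w_j(z-y)^{-p}\le C4^jw_j(x-y)^{-p}\qquad(p>2).
\end{equation}
Thus, up to constants, $\|\cdot\|_{(j)}$ is submultiplicative, and it dominates the operator norm. By Eq.~(\ref{dirac}) and integration by parts, $\|g_j\|_{(j)}$ and $\|\chi_j\|_{(j)}$ are bounded for every $q$.

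Put $V=M+V_\omega$ and define, when the inverse exists,
\[
\Omega_j=(1+\cC_jV)^{-1},\qquad T_j=V\Omega_j=T_j^*,\qquad U_j=2^j\chi_{j-1}T_j\chi_{j-1}.
\]
The operator $T_j$ is the effective potential at length $2^j$, and $U_j$ is its low momentum part in units of the kinetic energy at that length. If $\|U_j\|_{(j)}$ is small, the series $\Gamma_j=g_j-g_jU_jg_j+\cdots$ converges and $\|\Gamma_j\|_{(j)}\le C$. From $1+\cC_{j+1}V=(1+2^jg_jT_j)(1+\cC_jV)$ we get
\begin{equation}\label{flow}
\Omega_{j+1}=\Omega_j(1-2^j\Gamma_jT_j),\quad T_{j+1}=T_j-2^jT_j\Gamma_jT_j,\quad U_{j+1}=2\chi_j(U_j-U_j\Gamma_jU_j)\chi_j .
\end{equation}

The part of $U_j$ that scatters lower momenta into the $j$-th shell, and its local size, are
\[
Y_j=(1-\chi_{j+2})U_j\chi_{j+3},\qquad \alpha_j(x)^2=\sum_y4^jw_j(x-y)^3|Y_j(x,y)|^2 .
\]
For a square $Q$ of side $2^l$, in any position, let
\[
J_Q=\Big(\frac1{|Q|}\sum_{i\le l}\sum_{x\in Q}\alpha_i(x)^2\Big)^{1/2}.
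\]
Our control parameter is
\begin{equation}
\Phi_j=\max\Big\{\max_{i\le j,\ x,y}4^i|U_i(x,y)|,\ \max_{|Q|\le4^j}J_Q\Big\},
\end{equation}
with $\Phi_j=\infty$ if some $\Omega_i$, $i\le j$, does not exist. Below, $\delta$ is a fixed constant, small enough for Lemmas~\ref{local} and \ref{corrector}.

\begin{lemma}\label{local}
For a suitable $q$, the bound $\Phi_j\le\delta$ implies that $\Omega_{j+1}$ exists, that $\|U_i\|_{(i)}\le C\Phi_j$ for $i\le j+1$, and that $\Phi_{j+1}\le C\Phi_j$.
\end{lemma}

\begin{proof}
Let $b$ bound the $\ell^1$ norms of the kernels of all the $\chi_i$. It does not depend on $q$. Put $d=2^{-i}|x-y|\ge4$. In $\sum\chi_i(x,x')K(x',y')\chi_i(y',y)$, separate the terms with $|x'-y'|\ge\frac34|x-y|$. In every other term one of the $\chi_i$ spans a distance of at least $|x-y|/8$. Therefore
\[
4^{i+1}w_{i+1}(x-y)^q\,|2(\chi_iK\chi_i)(x,y)|\le\Big[8b^2\Big(\frac{1+d/2}{1+3d/4}\Big)^q+\frac{C_q}d\Big]\|K\|_{(i)} .
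\]
The ratio in parentheses is at most $\frac34$. Choose $q$, and then $R$, so that the bracket is at most $\frac14$ for $d\ge R$. Take $R$ larger than the range of $V$, so that $\|U_0\|_{(0)}\le(1+R)^q\Phi_j$.

If $\|U_i\|_{(i)}$ is small, then $K=U_i-U_i\Gamma_iU_i$ has norm at most $2\|U_i\|_{(i)}$. For $i<j$, Eq.~(\ref{flow}) then gives
\[
\|U_{i+1}\|_{(i+1)}\le\max\{(1+R)^q\Phi_j,\ \tfrac12\|U_i\|_{(i)}\}.
\]
Induction proves the bound for $i\le j$, and one more use of Eq.~(\ref{flow}) proves it for $i=j+1$. In particular $\alpha_{j+1}\le C\Phi_j$. Dividing a square of side $2^{j+1}$ into four gives $\Phi_{j+1}\le C\Phi_j$.
\end{proof}

\subsection{The correctors}

The operator $\Omega_j$ dresses a slowly varying function with its short distance corrections. It is a product of $j$ factors, and estimating them one at a time would lose a factor $e^{Cj\Phi_j}$. The following estimate has no such loss.

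\begin{lemma}\label{corrector}
Let $\Phi=\Phi_j\le\delta$ and $w(x)=w_j(x-x_0)^4$, with any $x_0$. If the Fourier transform of $f$ is supported in $\mathrm{supp}\,\chi_{j-1}$, then
\[
\|w(\Omega_jf-f)\|_4\le C\Phi\|wf\|_4 .
\]
\end{lemma}

\begin{proof}
\emph{Decomposition into shells.} Put $f_j=f$ and $f_i=(1-2^i\Gamma_iT_i)f_{i+1}$, so that $\Psi:=\Omega_jf=f_0$. For $i<j$ let $\psi_i=f_i-f_{i+1}$. Its Fourier transform is supported in $\mathrm{supp}\,g_i$. Set also $\psi_j=f$ and $\psi_l=0$ for $l>j$. The supports imply $\chi_{i-1}f_{i+1}=f_{i+1}$ and $\chi_{i+3}f_{i+1}=\chi_{i+3}\Psi$. Hence $\psi_i=-\Gamma_iU_if_{i+1}$ can be written as
\begin{equation}\label{para}
\psi_i=-\Gamma_iY_i\Psi-\Gamma_iU_i(1-\chi_{i+3})\sum_{l=1}^4\psi_{i+l}.
\end{equation}

\emph{Pointwise bounds.} Let $p_i=4^{-i}w_i^{-3}$ and $F=|w\Psi|^2$. Since $w(x)\le w(y)w_i(x-y)^4$ and $q\ge7$, any $K$ and $h$ satisfy $|wKh|^2\le C\|K\|_{(i)}^2\,p_i*|wh|^2$. For $Y_i$ we have the better bound
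\[
|wY_i\Psi|^2\le C\tilde\alpha_i^2\,(p_i*F),\qquad\tilde\alpha_i^2=\alpha_i^2+2^{i-j}\Phi^2 .
\]
To see it, split $\sum_yY_i(x,y)\Psi(y)$ at $|x-y|=2^j$ and apply the Cauchy--Schwarz inequality to each part. In the near part $w(x)\le16w(y)$, which gives $\alpha_i^2$. In the far part $\|Y_i\|_{(i)}\le C\Phi$ gives the coefficient $\Phi^2\sum_{|z|>2^j}4^{-i}w_i(z)^{11-2q}\le C2^{i-j}\Phi^2$. Equation~(\ref{para}) now yields
\begin{equation}\label{pointwise}
|w\psi_i|^2\le C\,p_i*\big[\tilde\alpha_i^2\,(p_i*F)\big]+C\Phi^2\sum_{l=1}^4p_i*|w\psi_{i+l}|^2 .
\end{equation}

\emph{Sum over scales.} Let $\cM$ be the Hardy--Littlewood maximal operator, which is bounded on $\ell^2$ and $\ell^4$ uniformly in $L$.\cite{Stein} For a dyadic square $Q$ of side $2^i$, $i<j$, put $\mu_Q=\sum_{x\in Q}\tilde\alpha_i(x)^2$. By the definition of $\Phi$, $\sum_{Q'\subset Q}\mu_{Q'}\le3\Phi^2|Q|$. Decomposing each level set of a function $h\ge0$ into maximal dyadic squares gives Carleson's inequality
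\[
\sum_Q\mu_Q\min_Qh\le3\Phi^2\sum_xh(x).
\]
On such a square, $p_i*F\le C\min_Q\cM F$. So for every $F'\ge0$,
\[
\sum_{i<j}\sum_x\tilde\alpha_i^2\,(p_i*F)(p_i*F')\le C\Phi^2\sum_x\cM F\,\cM F'\le C\Phi^2\|F\|_2\|F'\|_2 .
\]
Let $\mathcal S=\|(\sum_{i<j}|w\psi_i|^2)^{1/2}\|_4$. Sum Eq.~(\ref{pointwise}) over $i$ and pair it with $F'$, using $p_i*F'\le C\cM F'$ in the last term. By duality,
\begin{equation}\label{square}
\mathcal S^2\le C\Phi^2\big(\|w\Psi\|_4^2+\mathcal S^2+\|wf\|_4^2\big).
\end{equation}

\emph{Reconstruction.} We claim that $\|w(\Psi-f)\|_4\le C\mathcal S$. Replace $w$ by its convolution with the nonnegative function $4^j\chi_{j+5}(x,0)^2$. The new weight is comparable to $w$ and has Fourier support in $|k|\le2^{-j-3}$. Then $h_i=w\psi_i$ has Fourier support in $2^{-i-2}\le|k|\le2^{3-i}$, and the claim is the Littlewood--Paley inequality.

We recall its proof in $\ell^4$. Restrict $i$ to one residue class mod 8, and put $h=\sum h_i$ and $h_{>i}=\sum_{l>i}h_l=\chi_{i+4}h$. Both $|h_{>i}|$ and $|h_i|$ are at most $C\cM h$. In $\|h\|_4^4=\sum_{i,x}(|h_i+h_{>i}|^4-|h_{>i}|^4)$, the terms linear in $h_i$ vanish by momentum conservation. Hence $\|h\|_4^4\le C\sum_{i,x}|h_i|^2(\cM h)^2\le C\mathcal S^2\|h\|_4^2$, which proves the claim.

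The claim and Eq.~(\ref{square}) give the lemma when $\delta$ is small.
\end{proof}

\begin{lemma}\label{lipschitz}
If $\Phi_j\le\delta$, then $\|(\Omega_j-1)\chi_{j-1}\|\le C\Phi_j$. Moreover, $\phi_j=\min(\Phi_j,\delta)$ satisfies everywhere
\begin{equation}\label{lip}
|\phi_j(\omega,M)-\phi_j(\omega',M')|\le CW\|\omega-\omega'\|_2+C2^j\|M-M'\| .
\end{equation}
\end{lemma}

\begin{proof}
A column $f$ of $\chi_{j-1}(\cdot,x)$ has $\|w_j(\cdot-x)^4f\|_4\le C2^{-3j/2}$. For $K=(\Omega_j-1)\chi_{j-1}$, Lemma~\ref{corrector}, H\"older's inequality with exponents $(4,4,2)$ and Eq.~(\ref{conv}) give
\[
|K^*K(x,y)|\le C\Phi_j^24^{-j}w_j(x-y)^{-4}.
\]
This proves the first statement.

Denote by a dot the derivative along a line in $(\omega,M)$. Differentiating the definition of $T_i$ gives
\begin{equation}\label{variation}
\dot T_i=\Omega_i^*\dot V\Omega_i .
\end{equation}
Where $\Phi_j<\delta$ and for $i\le j$, the same H\"older estimate yields
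\begin{equation}\label{sens}
|\dot U_i(x,y)|^2+|\dot Y_i(x,y)|^2\le C16^{-i}\sum_z\frac{W^2|\dot\omega_z|^2+\|\dot M\|^2}{w_i(z-x)^8\,w_i(z-y)^8},
\end{equation}
where $\omega_z=(\omega_{z,a})_a$. In particular,
\begin{equation}\label{sens2}
|\dot U_i(x,y)|+|\dot Y_i(x,y)|\le C4^{-i}w_i(x-y)^{-4}\big(W\|\dot\omega\|_2+2^i\|\dot M\|\big).
\end{equation}

The quantity $J_Q$ is a Euclidean seminorm of $(Y_i)_{i\le l}$, so $|\dot J_Q|$ is at most the same seminorm of $(\dot Y_i)_{i\le l}$. We sum the $\dot\omega$ part of Eq.~(\ref{sens}) over all $x,y$, and the $\dot M$ part over $x\in Q$ and all $y$. This gives
\[
|\dot J_Q|^2\le C\sum_{i\le l}\big(4^{i-l}W^2\|\dot\omega\|_2^2+4^i\|\dot M\|^2\big)\le C\big(W^2\|\dot\omega\|_2^2+4^l\|\dot M\|^2\big).
\]

It remains to check that $\phi_j$ is continuous. The function $\Phi_j$ is continuous on the open set where it is finite. Along a convergent sequence with $\Phi_j\le\delta$, the $\Omega_i$ stay bounded by Eq.~(\ref{flow}), so they exist at the limit. Thus $\phi_j$ is continuous, and integration along segments gives Eq.~(\ref{lip}).
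\end{proof}

\subsection{The critical mass}

The uniform law is a Lipschitz image of the Gaussian law. By Gaussian concentration,\cite{Ledoux} a real function $F(\omega)$ with Lipschitz constant $b$ for the $\ell^2$ norm obeys
\begin{equation}\label{conc}
\PP(|F-\E F|>t)\le2e^{-t^2/b^2},\qquad\mathrm{Var}\,F\le b^2 .
\end{equation}

Let $\Theta_j=\min(1,2-2\phi_j/\delta)$. This cutoff equals 1 for $\Phi_j\le\delta/2$ and 0 for $\Phi_j\ge\delta$, and products with $\Theta_j$ are set to zero where it vanishes. It is invariant under translations of $\omega$, so $\E[\Theta_j^2T_i]$ is a Fourier multiplier for $i\le j$. Let $\iota$ be the isometry from $\mathbb C^n$ onto the constant functions, and define the renormalized mass at scale $j$ by
\[
\mathcal F_j(M)=\E[\Theta_j^2\,\iota^*T_j\iota].
\]

\begin{lemma}\label{tuning}
If $\beta$ is small enough, there are Hermitian matrices $M_0=0,M_1,\dots,M_N$ such that
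\[
\mathcal F_j(M_j)=0,\qquad\E\phi_j(M_j)\le C\beta,\qquad\|M_{j+1}-M_j\|\le CW^22^{-j}.
\]
\end{lemma}

\begin{proof}
\emph{Fluctuations.} Fix $j$ and $M$, write $\Theta=\Theta_j$, and let $i\le j$. By Lemma~\ref{local} and Eqs.~(\ref{lip}) and (\ref{sens2}), the functions $\Theta Y_i(x,y)$ and $\Theta^2U_i(x,y)$ of $\omega$ have Lipschitz constant $CW4^{-i}w_i(x-y)^{-4}$. Similarly, $\Theta J_Q$ has Lipschitz constant $CW$.

Since $\E[\Theta U_i]$ is a Fourier multiplier and $(1-\chi_{i+2})\chi_{i+3}=0$, we have $\E[\Theta Y_i]=0$. Equation~(\ref{conc}) gives
\begin{equation}\label{varY}
\E|\Theta Y_i(x,y)|^2\le CW^216^{-i}w_i(x-y)^{-8},\qquad\E(\Theta J_Q)^2\le CNW^2=C\beta^2 .
\end{equation}

\emph{Means.} Let $t_i(k)$ be the symbol of $\E[\Theta^2T_i]$, and write $t_{l+1}-t_l=-2^{-l}\Sigma_l$ for $l<j$. For $|k|\le2^{-l-3}$, Eq.~(\ref{flow}) shows that $\Sigma_l(k)$ is the symbol of $\E[\Theta^2Y_l^*\Gamma_lY_l]$. By Eq.~(\ref{varY}), the kernel of this operator is at most $CW^24^{-l}w_l^{-4}$. For these $k$ it follows that
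\begin{equation}\label{sigma}
|\Sigma_l(0)|\le CW^2,\qquad|\Sigma_l(k)-\Sigma_l(0)|\le CW^22^l|k| .
\end{equation}

Now let $k\in\mathrm{supp}\,\chi_{i-1}$. Equation~(\ref{sigma}) applies to $l\le i-5$. For the at most four remaining $l<i$, $\Sigma_l(k)$ is the symbol of $\E[\Theta^2U_l\Gamma_lU_l]$ and is bounded by $C\E\phi_j^2$. Also $|t_0(k)-t_0(0)|\le CW|k|$. Summing over $l$, and using $t_j(0)=\mathcal F_j(M)$, we find
\[
2^i|t_i(k)-t_i(0)|\le C(W+NW^2+\E\phi_j^2),\qquad2^i|t_i(0)|\le2^i|\mathcal F_j(M)|+CW^2 .
\]
If $\mathcal F_j(M)=0$, Fourier inversion therefore gives $4^i|\E[\Theta^2U_i(x,y)]|\le C(\beta+\E\phi_j^2)$.

\emph{Improving the bound.} Suppose that $\E\phi_j\le\delta/4$. By Eqs.~(\ref{lip}) and (\ref{conc}),
\begin{equation}\label{rare}
\PP(\phi_j\ge\delta/2)\le2e^{-c/W^2},\qquad\E\phi_j^2\le(\E\phi_j)^2+CW^2 .
\end{equation}
Suppose also that $\mathcal F_j(M)=0$. The variable $\Theta^2\Phi_j$ is at most the maximum of the variables $4^i|\Theta^2U_i(x,y)|$ and $\Theta J_Q$. There are at most $C^N$ of them. Each has Lipschitz constant $CW$ and mean at most $C(\beta+\E\phi_j^2)$. By Eq.~(\ref{conc}) and a union bound, taking the maximum adds at most $CW\sqrt N=C\beta$ to the mean. With Eq.~(\ref{rare}) we obtain $\E\phi_j\le C_0[\beta+(\E\phi_j)^2]$.

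Setting $\delta_1=\min\{\delta/4,1/(2C_0)\}$, we have shown that
\begin{equation}\label{boot}
\mathcal F_j(M)=0\ \text{ and }\ \E\phi_j(M)\le\delta_1\quad\Longrightarrow\quad\E\phi_j(M)\le2C_0\beta .
\end{equation}

\emph{Induction.} For $j=0$ and $M=0$ we have $\Phi_0\le CW$, so $\Theta_0=1$, $\mathcal F_0(0)=0$, and Eq.~(\ref{boot}) applies. Assume that $\mathcal F_j(M_j)=0$ and $\E\phi_j(M_j)\le2C_0\beta$. On the ball $\|M-M_j\|\le2^{-j}W$, Lemmas~\ref{local} and \ref{lipschitz} give $\E\phi_{j+1}(M)\le C\beta\le\delta_1$. So Eq.~(\ref{rare}) holds there at level $j+1$.

We have $\|\iota^*T_j\iota\|\le C2^{-j}$ where $\Theta_j\ne0$. Equations~(\ref{sigma}) and (\ref{rare}) then imply
\[
\|\mathcal F_{j+1}(M_j)\|\le C2^{-j}(W^2+e^{-c/W^2})\le C2^{-j}W^2 .
\]
Next we vary $M$ in the ball. By Eq.~(\ref{variation}) and Lemma~\ref{lipschitz}, $\iota^*\dot T_{j+1}\iota=\dot M+O(\phi_{j+1})\|\dot M\|$. The derivative of $\Theta_{j+1}^2$ is $O(2^j)\|\dot M\|$, and it vanishes unless $\phi_{j+1}\ge\delta/2$. Hence
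\[
\dot{\mathcal F}_{j+1}=\dot M+O(\beta+e^{-c/W^2})\|\dot M\|.
\]
For small $\beta$, the map $M\mapsto M-\mathcal F_{j+1}(M)$ is therefore a contraction of the ball into itself, with constant $\frac12$. Its fixed point $M_{j+1}$ lies within $CW^22^{-j}$ of $M_j$, and Eq.~(\ref{boot}) closes the induction.
\end{proof}

We define $M_c=M_N$. The symmetries listed in Theorem~\ref{main} preserve $\Phi_j$ and commute with $\mathcal F_j$. By uniqueness of the fixed points, they leave every $M_j$ invariant.

\subsection{The renormalized gap}

We now fix $\varepsilon$, and choose $\rho>0$ small depending on $\varepsilon$. We then take $N=\lfloor\beta_1^2/W^2\rfloor$, with $\beta_1$ small depending on $\rho$. By Lemma~\ref{tuning} and Eq.~(\ref{conc}),
\begin{equation}\label{good}
\PP\big(\Phi_N(M_c)>\rho^2\big)\le2e^{-c\rho^4/W^2}.
\end{equation}

\begin{lemma}\label{gap}
Let $M$ be $\varepsilon$-gapped, with $m=\|M\|\ge2^{-N}$ sufficiently small. If $\Phi_N(M_c)\le\rho^2$, then on the torus $\|H(M_c+M)^{-1}\|\le C/(\varepsilon m)$.
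\end{lemma}

\begin{proof}
Choose $j\le N$ with $\rho/2<2^jm\le\rho$. By Eq.~(\ref{lip}), $\Phi_j(M_c+tM)\le C\rho<\delta$ for $0\le t\le1$. Integrating Eq.~(\ref{variation}) in $t$ and using Lemma~\ref{lipschitz}, we get
\begin{equation}\label{Ufinal}
U_j(M_c+M)=2^j\chi_{j-1}^2M+O(\rho^2)
\end{equation}
in operator norm. From here on, all operators are evaluated at $M_c+M$.

Choose $C_1$ so that $\|\cD(k)^{-1}\|\le1/(2m)$ for $|k|\ge C_1m$. For $|k|\le C_1m$ we have $\chi_j=1$ and $\cD(k)=k\cdot\nabla\cD(0)+O(m^2)$. Hence both $\cD+M$ and $\cD+\chi_jM$ have inverses of norm at most $2/(\varepsilon m)$.

The operator $\cD+\chi_jT_j$ preserves the space of functions with Fourier support in $\mathrm{supp}\,\chi_j$. By Eq.~(\ref{Ufinal}), it equals $\cD+\chi_jM+O(\rho m)$ on that space. For small $\rho/\varepsilon$ it is invertible there, and $\mathcal R=(\cD+\chi_jT_j)^{-1}\chi_j$ satisfies $\|\mathcal R\|\le4/(\varepsilon m)$ and $\mathcal R=\chi_{j-1}\mathcal R\chi_{j-1}$.

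The definitions give $H\Omega_j=\cD+\chi_jT_j$ and $H\cC_j\Omega_j^*=1-\chi_j\Omega_j^*$. They also give $\cC_i\Omega_i^*=\Omega_i\cC_i$, so that
\[
\cC_{i+1}\Omega_{i+1}^*-\cC_i\Omega_i^*=2^i\Omega_{i+1}g_i\Omega_i^*=2^i\Omega_i\Gamma_i\Omega_i^* .
\]
Therefore
\[
H^{-1}=\sum_{i<j}2^i\Omega_i\Gamma_i\Omega_i^*+\Omega_j\mathcal R\Omega_j^* .
\]
Since $\|\Omega_i\chi_{i-1}\|\le C$ by Lemma~\ref{lipschitz}, the norm is at most $C2^j+C/(\varepsilon m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Localization.} We apply Lemma~\ref{criterion} with $\gamma=\varepsilon m/C$. For small $W$ we have $\zeta\ge e^{-N}$ and $\ell\le C_\varepsilon N2^N\ll L$. On functions supported in $X$, the operators on the torus and on $\mathbb Z^2$ thus coincide. By Lemma~\ref{gap} and Eq.~(\ref{good}), Eq.~(\ref{localgap}) fails with probability at most $2e^{-c\rho^4/W^2}$. For small $\beta_1$ and $W$ this is below $e^{-K_0N}\le\zeta^{K_0}$. We obtain localization with $\xi\le C_\varepsilon/m$ for $2^{-N}\le m\le c$. After decreasing $c$, we have $2^{-N}\le e^{-c/W^2}$.

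\emph{Invariants.} Dilate $M$ to $M'=cM/m$. All points of this ray are localized. The operator $\cD+M'$ has no spectrum within $\varepsilon c/2$ of zero, while $\|M_c+V_\omega\|\le CW$. So $\cD+M'+t(M_c+V_\omega)$ is gapped for $0\le t\le1$. Finally, $\cD+M'$ is joined to $\cD+M$ by gapped clean operators. Lemma~\ref{constant} applies along the whole path.

\emph{Equation~(\ref{born}).} Choose $j$ with $2^j$ of order $W^{-1/2}$. By Lemma~\ref{tuning}, $M_j=O(W^2)$ and $M_c-M_j=O(W^{5/2})$. At $M_j$ we have $\|\cC_jV\|\le CW^{1/2}$ for every $\omega$. The series $T_j=V-V\cC_jV+\cdots$ therefore converges, and by Eq.~(\ref{rare}) the cutoff can be dropped from $\mathcal F_j(M_j)=0$ with an exponentially small error.

The terms with four or more factors $V$ sum to $O(W^48^j)=O(W^{5/2})$. Since $\cC_j\iota=0$ and the odd moments of $\omega$ vanish, the cubic term contributes $O(W^44^j)$. Thus
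\[
M_j=\iota^*\E[V_\omega\cC_jV_\omega]\iota+O(W^{5/2}).
\]
The expectation involves $\cC_j(x,y)$ only at bounded distances, where it equals $\cD^{-1}(x,y)+O(2^{-j})$. This gives Eq.~(\ref{born}).
\end{proof}

\section{Quantum wells in the spin-Hall regime}

We return to Eq.~(\ref{H0}), with $A\ne0$. We take for $\cD$ the operator $H_0$ at $\Delta=0$, so that the on-site matrix is $\Delta\sigma_z-E_F$, and we write $s^2=\sin^2k_1+\sin^2k_2$.

If $|\Delta|+|E_F|\le W/2$, an admissible constant potential cancels the on-site matrix. Arbitrarily large regions then resemble the gapless operator $\cD$, and $E_F$ lies in the almost sure spectrum. The TAI regions below are therefore mobility gaps filled with spectrum.

\subsection{$S_z$-conserving wells}

For $|D|<|B|$, define the positive number
\[
I=\int\frac{d^2k}{(2\pi)^2}\,\frac{\lambda}{A^2s^2+(B^2-D^2)\lambda^2}.
\]

\begin{theorem}\label{conserving}
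Let $\Lambda=0$, $|D|<|B|$ and $0<\theta<1$. There are $c,C>0$ and, for every small $W>0$, numbers
\[
\Delta_c=-\frac{BI}{12}W^2+O(W^{5/2}),\qquad E_c=-\frac{DI}{12}W^2+O(W^{5/2}),
\]
such that all points with
\begin{equation}\label{cones}
e^{-c/W^2}\le|\Delta-\Delta_c|\le c,\qquad|E_F-E_c|\le\theta|\Delta-\Delta_c|
\end{equation}
are localized, with $\xi\le C/|\Delta-\Delta_c|$. They have $|C_s|=1$ if $(\Delta-\Delta_c)/B>0$, and $C_s=0$ otherwise. Each is joined to the corresponding clean insulator by a path of localized points in $(\Delta,E_F,W)$. The segment $E_F=E_c$, $|\Delta-\Delta_c|<e^{-c/W^2}$ contains a point that is not localized.
\end{theorem}

\begin{proof}
In the spin-up block,
\[
\cD(k)^{-1}=\frac{(D-B\sigma_z)\lambda+A(\sin k_1\,\sigma_x+\sin k_2\,\sigma_y)}{A^2s^2+(B^2-D^2)\lambda^2}.
\]
So Eq.~(\ref{dirac}) holds and $\cB(0)=I(D-B\sigma_z)/12$. Conjugation by $\sigma_z$, combined with $x\to-x$, preserves $\cD$ and the law of the disorder. Hence $M_c$ is diagonal, and we define $\Delta_c$ and $E_c$ by $M_c=\Delta_c\sigma_z-E_c$.

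On the set (\ref{cones}), the matrix $M=(\Delta-\Delta_c)\sigma_z-(E_F-E_c)$ is $\varepsilon$-gapped with $\varepsilon=(1-\theta)/(1+\theta)$, so Theorem~\ref{main} applies. In $\cD+M$ we can turn off $E_F-E_c$ and $D$ without closing the gap, which gives the values of $C_s$. The path in the proof of Theorem~\ref{main} stays within the three parameter family. The last statement follows from Lemma~\ref{constant}.
\end{proof}

The theorem covers both $S_z$-conserving parameter sets of Ref.~\onlinecite{Prodan}. Since $\Delta_c/B<0$, the QSH cone extends into the range of masses where the clean well is trivial, and this part of the cone is the TAI. For the HgTe/CdTe values $B<D<0$, its tip moves to positive mass and to higher energy, as observed in the simulations.

\subsection{$S_z$-nonconserving wells}

Theorem~\ref{main} holds with its exponentially small window also for $\Lambda\ne0$. However, $M_c$ need not lie in the plane spanned by $1$ and $\sigma_z$, so tuning $\Delta$ and $E_F$ may not reach it. Equation~(\ref{born}) bounds its distance from that plane.

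\begin{theorem}\label{rashba}
Let $\nu=|A|/\sqrt{A^2+\Lambda^2}$, $|D|<\nu|B|$ and $0<\theta<1$. Put
\[
\Delta_b=\frac{W^2}{48}\,\mathrm{tr}\,[\sigma_z\cD^{-1}(0,0)],\qquad E_b=-\frac{W^2}{48}\,\mathrm{tr}\,\cD^{-1}(0,0).
\]
There are $c,C>0$ such that, for small $W$, all points with $CW^{5/2}\le|\Delta-\Delta_b|\le c$ and $|E_F-E_b|\le\theta\nu|\Delta-\Delta_b|$ are localized. Their $\mathbb Z_2$ index is 1 if $(\Delta-\Delta_b)/B>0$, and 0 otherwise. Each is joined to the corresponding clean insulator by a path of localized points in $(\Delta,E_F,W)$. If $D=0$ and $|\Lambda|\le|A|$, then $\Delta_b/B<0$, so there is a TAI region.
\end{theorem}

\begin{proof}
With $\mu=\Delta-B\lambda$, the matrix $(H_0+D\lambda)^2$ has the doubly degenerate eigenvalues
\[
A^2s^2+(\mu\pm\Lambda s)^2\ge\max(A^2s^2,\nu^2\mu^2).
\]
This gives Eq.~(\ref{dirac}). It also shows that the linearized operator with mass $m\sigma_z$ has no spectrum within $\nu|m|$ of zero. By time reversal symmetry, $\cD^{-1}(0,0)$ compressed to either orbital is a scalar, so $W^2\cB(0)=\Delta_b\sigma_z-E_b$. Thus
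\[
M=\Delta\sigma_z-E_F-M_c=(\Delta-\Delta_b)\sigma_z-(E_F-E_b)+O(W^{5/2})
\]
is $\varepsilon$-gapped with $\varepsilon=(1-\theta)\nu/4$ when $C$ is large. Theorem~\ref{main} gives localization.

For the path, move away from $(\Delta_b,E_b)$ along a ray until $|\Delta-\Delta_b|=c$, where there is a spectral gap, and then turn off $W$. In the clean model, $E_F$, $D$ and $\Lambda$ can be turned off in this order without closing the gap. Lemma~\ref{constant} then gives the index.

For $D=0$, we have $\mathrm{tr}[\sigma_z\cD(k)^{-1}]=\partial_\mu\ln|\det H_0|$ at $\mu=-B\lambda$, and
\[
\partial_\mu|\det H_0|=4\mu\,[\mu^2+(A^2-\Lambda^2)s^2].
\]
This has the sign of $-B$ when $|\Lambda|\le|A|$.
\end{proof}

This includes the values $A=B=1$, $D=0$, $\Lambda=0.5$ of Refs.~\onlinecite{Prodan,Yamakage}.

\subsection{Wells with hopping disorder}

Set $A=1$ and $\Lambda=0$. We keep the on-site disorder and add, with the same strength $W$, one independent variable for each bond. In the spin-up block it multiplies
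\begin{equation}\label{bond}
v_{x,a}=|x\rangle\langle x+e_a|\otimes b_a+\mathrm{h.c.},\qquad b_a=\tfrac12(\sigma_z-i\sigma_a),\qquad a=1,2,
\end{equation}
where $e_1,e_2$ are the lattice unit vectors, $\sigma_1=\sigma_x$ and $\sigma_2=\sigma_y$. The spin-down block is the complex conjugate. Equation~(\ref{bond}) describes a joint fluctuation, of zero mean, of the amplitudes $A$ and $B$ on one bond.

\begin{theorem}\label{distinct}
For every small $W_1>0$ there is $D_1>0$ such that the following holds whenever $|B|\le|D|\le D_1$. The phase diagram in $(\Delta,E_F,W)$ contains an open set of localized points with $|C_s|=1$ around $(W_1^2/24,0,W_1)$. No path of localized points in this diagram joins that set to the plane $W=0$.
\end{theorem}

\begin{proof}
We first take $B=D=0$ and $W=W_1$. Then $\cD(k)=\sin k_1\,\sigma_x+\sin k_2\,\sigma_y$ vanishes at $(0,0)$, $(\pi,0)$, $(0,\pi)$ and $(\pi,\pi)$. With a $2\times2$ unit cell these four points fold onto $k=0$, and Eq.~(\ref{dirac}) holds with $n=8$.

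On the original lattice, $\cD^{-1}(x,x)=0$ and $\cD^{-1}(x+e_a,x)=i\sigma_a/2$. The on-site disorder therefore does not contribute to $\cB$. Since $b_a\sigma_ab_a=-ib_a$, each bond gives $v_{x,a}\cD^{-1}v_{x,a}=\frac12v_{x,a}$. Hence
\[
\cB(k)=\tfrac1{24}\sum_{a=1,2}(\cos k_a\,\sigma_z+\sin k_a\,\sigma_a).
\]
At $\Delta=W^2/24$ and $E_F=0$, in the basis of the four Dirac points,
\[
M=\Delta\sigma_z-M_c=\tfrac{W^2}{24}\,\mathrm{diag}(-1,1,1,3)\otimes\sigma_z+O(W^{5/2}).
\]
This matrix is $\frac14$-gapped for small $W$. By Theorem~\ref{main}, the point is localized and has the Chern number of $\cD+M$.

In the folded zone, the singular values of $\cD(k)+M$ are at least $c(W^2+|k|)$. This symbol differs from that of $\cD+\Delta\sigma_z-W^2\cB$ by $O(W^{5/2}+W^2|k|)$, so the two operators have the same Chern number. The second one is the spin-up block of Eq.~(\ref{H0}) with
\[
A_{\rm eff}=1-W^2/24,\qquad B_{\rm eff}=-W^2/48,\qquad\Delta_{\rm eff}=-W^2/24 .
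\]
Since $\Delta_{\rm eff}/B_{\rm eff}=2$, we get $|C_s|=1$. Localized points form an open set in all the parameters, so by Lemma~\ref{constant} this persists for small $B,D$ and nearby $(\Delta,E_F,W)$.

It remains to show that $C_s=0$ at every localized point with $W=0$ when $|B|\le|D|$. At such a point Eq.~(\ref{loc}) bounds the resolvent, so $E_F$ lies in a spectral gap. If both bands are full or both are empty, then $C_s=0$. Otherwise, consider the four momenta above, where $\lambda=0,4,8$ and the spin-up block is diagonal, with entries
\[
\Delta-(D+B)\lambda\qquad\text{and}\qquad-\Delta-(D-B)\lambda .
\]
At each of these momenta $E_F$ lies strictly between the two entries. Both entries are monotone in $\lambda$ in the same direction, so they cannot exchange sides of $E_F$. Half their difference, $\Delta-B\lambda$, thus has a fixed sign on $[0,8]$, and $C_s=0$. Lemma~\ref{constant} now excludes a connecting path.
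\end{proof}

The phase of Theorem~\ref{distinct} is distinct by the test proposed in Ref.~\onlinecite{Prodan}, namely connectivity in $(\Delta,E_F,W)$ at fixed material parameters. Its invariant is that of an ordinary QSH insulator.

\section{Conclusions}

A weakly disordered two dimensional lattice Dirac operator has the insulating phases of the clean operator, shifted by a single matrix $M_c$, down to renormalized masses $e^{-c/W^2}$. For $S_z$-conserving HgTe/CdTe wells, this confines the transition along the axis of the two cones to an exponentially narrow interval. With on-site disorder, the TAI regions that we construct are connected to the clean QSH phase, with or without $S_z$ conservation. With hopping disorder the connection can fail.

All of these statements concern small $W$. The matrix $M_c$ is defined by the recursion of Lemma~\ref{tuning}, and we have evaluated only its leading term. The phase diagram at strong disorder, the region outside the cones, and the metallic phase expected for $\Lambda\ne0$ are not treated here.

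\end{document}
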